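\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}

\title{The Kazhdan Constant of $\SAut(F_n)$ via Almost Commuting Projections}
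\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Kazhdan constant of the special automorphism group of the free group $F_n$, with respect to the Nielsen moves, for every sufficiently large $n$. It equals $\sqrt{2\theta_n/(n(n-1))}$, where $\theta_n$ is the least eigenvalue of an explicit Jacobi matrix. Exactly one irreducible unitary representation attains the spectral gap, and it comes from the action on $\bF_2^n$. As a consequence, among all finite groups, $\bZ/2$ has the product replacement walk with the smallest spectral gap.

The main tool is an estimate valid in every unitary representation: the projections onto the vectors fixed by the special automorphism groups of two standard free factors almost commute, with an error that decays exponentially in the rank of their intersection.
\end{abstract}

\tableofcontents

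\section{Introduction}

All representations in this paper are unitary, and they may be infinite-dimensional. Let $\Gamma$ be a group with a finite symmetric generating set $\calN$. Its \emph{Kazhdan constant} is
$$\kappa(\Gamma,\calN):=\inf_{(\pi,\xi)}\ \max_{s\in\calN}\|\pi(s)\xi-\xi\|,$$
where $\pi$ ranges over the representations without nonzero invariant vectors and $\xi$ over their unit vectors. The group has \emph{property (T)} when this number is positive. A companion quantity is the \emph{spectral gap}
$$\mu(\Gamma,\calN):=\inf_{(\pi,\xi)}\langle\pi(\Delta)\xi,\xi\rangle,\qquad\text{where}\quad \Delta:=\sum_{s\in\calN}(1-s).$$
These numbers control the expansion of all Schreier graphs of $\Gamma$ at once. They are hard to compute, because the infimum runs over a family of representations that usually cannot be classified. We will compute them in terms of the following objects.

\paragraph{Automorphisms of Free Groups.} Let $F_n$ be free on $x_1,\dots,x_n$. For $i\neq j$ define automorphisms
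$$\rho_{ij}:x_i\mapsto x_ix_j\qquad\text{and}\qquad\lambda_{ij}:x_i\mapsto x_jx_i,$$
both fixing the other generators. We call $\rho_{ij}^{\pm1}$ and $\lambda_{ij}^{\pm1}$ the \emph{Nielsen moves} with \emph{target} $i$ and \emph{multiplier} $j$. The set $\calN_n$ of all $4n(n-1)$ moves generates $\SAut(F_n)$, the group of automorphisms that have determinant one on $\bZ^n$. We write $\kappa_n$ and $\mu_n$ for its Kazhdan constant and spectral gap. The work of Kaluba, Kielak and Nowak \cite{KKN} and an example of \.Zuk (see \cite{Sha,Kas}) show that $c/\sqrt n\le\kappa_n\le\sqrt{2/n}$ for large $n$, with a constant factor between the two bounds.

\paragraph{The Binary Representation.} Abelianizing and reducing modulo $2$ gives an action of $\SAut(F_n)$ on $\bF_2^n\setminus\{0\}$. We call the resulting representation on functions of mean zero the \emph{binary representation} and denote it by $\pi_2$. It is irreducible, since the action is doubly transitive.

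\paragraph{A Jacobi Matrix.} Let $J_n$ be the symmetric tridiagonal matrix of size $n-1$ with entries
$$J_n(k,k)=k(n+1),\qquad J_n(k,k+1)=-(k+1)\sqrt{k(n-k-1)},$$
and let $\theta_n$ be its least eigenvalue. The characteristic polynomial of $J_n$ has integer coefficients, so $\theta_n$ is an algebraic integer.

\subsection{Results}

\paragraph{The Kazhdan Constant.} Our main result is an exact formula.

\begin{theorem}[Formula for the Kazhdan constant]\label{thm:main}
There is $n_0$ such that for every $n\ge n_0$,
$$\mu_n=4\theta_n\qquad\text{and}\qquad\kappa_n=\sqrt{\frac{2\theta_n}{n(n-1)}}.$$
Moreover $n-3-o(1)\le\theta_n<n-3$, and $\mu_n$ is the least eigenvalue of $\pi_2(\Delta)$.
\end{theorem}

Every other irreducible representation misses this value by a fixed amount.

\begin{theorem}[Uniqueness of the extremal representation]\label{thm:unique}
There is $\varepsilon_0>0$ such that, for all large $n$, every representation $\pi$ of $\SAut(F_n)$ that contains neither the trivial representation nor $\pi_2$ satisfies
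$$\pi(\Delta)\ge4(n-3)+\varepsilon_0.$$
\end{theorem}

\begin{remark}[Quotients]
Both formulas in Theorem \ref{thm:main} pass to every quotient through which $\pi_2$ factors, if the images of the moves are counted with multiplicity. The images of $\SAut(F_n)$ in $\mathrm{Out}(F_n)$ and in $\SL_n(\bZ)$ are examples.
\end{remark}

\begin{remark}[Scope]
The threshold $n_0$ is effective, but we have not computed it, and we obtain nothing in small rank. Apart from textbook facts, the proof uses one external result, the computer-assisted bound of \cite{KKN} stated as Theorem \ref{thm:KKN} below.
\end{remark}

\paragraph{Product Replacement.} Let $G$ be a finite group. The \emph{product replacement walk} on generating $n$-tuples of $G$ applies a uniformly random Nielsen move at each step. Its spectral gap on a connected component is one minus the second largest eigenvalue of the transition matrix.

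\begin{corollary}[The slowest product replacement walk]\label{cor:pra}
Let $n\ge n_0$ and let $G$ be a nontrivial finite group. On each connected component, the product replacement walk has spectral gap at least
$$\frac{\theta_n}{n(n-1)}=\frac1{n+2+o(1)}.$$
Equality holds whenever $G$ maps onto $\bZ/2$.
\end{corollary}

\paragraph{Almost Commuting Projections.} For $I\subset[n]$, let $\Gamma_I$ be generated by the moves with target and multiplier in $I$, and let $P_I$ be the orthogonal projection onto the $\Gamma_I$-fixed vectors. The preceding results rest on the following estimate.

\begin{theorem}[Almost commuting projections]\label{thm:squares}
There are absolute constants $C,c>0$ such that in every representation of $\SAut(F_n)$, and for all $I,J\subset[n]$,
$$\|P_IP_J-P_{I\cup J}\|\le C\,|I\setminus J|\,e^{-c|I\cap J|}.$$
\end{theorem}

\subsection{Structure of the Paper}

Section \ref{sec:related} reviews earlier work, and Section \ref{sec:prelim} collects the facts that we use.

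Section \ref{sec:squares} proves Theorem \ref{thm:squares}. Arguments for linear groups typically analyze the spectral measure of an abelian normal subgroup of a parabolic subgroup. The corresponding subgroups of $\SAut(F_n)$ are not abelian. We use instead that the quotient of two suitable random automorphisms nearly always lies in one fixed conjugacy class.

Sections \ref{sec:energy} and \ref{sec:rigidity} are independent of each other. The first shows that $\Delta$ is at least $(8-o(1))n$ on the orthogonal complement of the vectors that depend on one generator. The second shows that a vector which imitates $\pi_2$ up to a small constant error is close to a genuine copy of $1\oplus\pi_2$, with constants that do not depend on $n$.

Section \ref{sec:bottom} combines the two by a second order perturbation argument. Section \ref{sec:future} lists some questions.

\subsection{Definitions and Conventions}

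Automorphisms are composed as maps, from right to left. We write $\Gamma=\SAut(F_n)$ and abbreviate $\pi(g)\xi$ to $g\xi$. The sets $I\cup\{i\}$ and $I\setminus\{i\}$ are written $I+i$ and $I-i$. The group $F_I$ is generated by the $x_i$ with $i\in I$, and $w_I$ is the product of these generators in increasing order. The \emph{indices} of a move are its target and its multiplier.

Let $A_{ij}$ be the sum of the four moves with target $i$ and multiplier $j$, and put
$$\Delta_{ij}:=8-A_{ij}-A_{ji},\qquad\Delta_I:=\sum_{\{i,j\}\subset I}\Delta_{ij}.$$
Thus $0\le\Delta_{ij}\le16$ and $\Delta=\Delta_{[n]}$.

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. A quantity is \emph{negligible} if it is $O(n^{-a})$ for every $a$. All error terms are uniform over representations and vectors.

\section{Motivation and related work}\label{sec:related}

\subsection{Explicit Kazhdan Constants}

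The problem of computing Kazhdan constants is discussed by de la Harpe and Valette \cite{HV}, who record Serre's question about $\SL_3(\bZ)$. Burger \cite{Bur} obtained the first partial bounds. Shalom \cite{Sha} treated $\SL_n(\bZ)$ with the elementary matrices, and Kassabov \cite{Kas} found the correct order $n^{-1/2}$. Exact values are rare. The only infinite examples known to Kaluba and Kielak \cite{KK} are the groups acting on $\widetilde A_2$-buildings studied by Cartwright, M{\l}otkowski and Steger \cite{CMS}.

For $\Aut(F_n)$, property (T) itself was open for a long time. Using Ozawa's sum of squares criterion \cite{Oza}, it was proved by Kaluba, Nowak and Ozawa for $n=5$ \cite{KNO}, by Kaluba, Kielak and Nowak for $n\ge6$ \cite{KKN}, and by Nitsche for $n=4$ \cite{Nit}. The resulting bounds do not identify the leading constant of $\kappa_n$. Even for the quotient $\SL_n(\bZ)$, the lower bound $\sqrt{0.5(n-2)/(n(n-1))}$ of \cite{KKN} is asymptotically half of \.Zuk's upper bound.

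\subsection{Random Walks on Generating Tuples}

The product replacement algorithm was introduced in \cite{CLMNO} to sample random elements of a finite group. Lubotzky and Pak \cite{LP} observed that $\kappa_n$ bounds its rate of convergence for all groups simultaneously. For $G=\bZ/2$ the walk lives on the hypercube with the origin removed. It was studied by Diaconis and Saloff-Coste \cite{DS}, Chung and Graham \cite{CG}, and Ben-Hamou and Peres \cite{BP}. Its Hamming weight is a birth and death chain, and this chain is the source of $J_n$.

Theorem \ref{thm:main} resembles Aldous' spectral gap conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. In both cases a gap defined by all representations is already seen in one small permutation representation.

\subsection{Angles and Double Cosets}

Angles between spaces of fixed vectors are a standard tool for property (T); see \cite{Bur,DJ,EJ}. That a generic product of double cosets can be a single double coset is familiar from the work of Olshanski and Neretin on infinite-dimensional groups, and Neretin \cite{Ner} describes such a multiplication for $\Aut(F_\infty)$. Section \ref{sec:squares} uses a quantitative, finite rank form of this phenomenon. The decomposition in Section \ref{sec:energy} is modelled on that of Hoeffding and Efron--Stein \cite{ES}. The first step in the proof of Theorem \ref{thm:rigid} is the usual induction argument by which property (T) passes to subgroups of finite index \cite{BHV}.

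\section{Preliminaries on Nielsen Moves and Spectral Gaps}\label{sec:prelim}

\subsection{Nielsen Moves}

For $w\in F_{[n]-i}$, let $\rho_i(w)$ and $\lambda_i(w)$ send $x_i$ to $x_iw$ and $wx_i$ respectively, and fix the other generators. These are products of moves with target $i$. The map $\rho_i$ is a homomorphism, $\lambda_i$ is an antihomomorphism, and their images commute. If $\phi$ fixes $x_i$ and preserves $F_{[n]-i}$, then
\begin{equation}\label{eq:conj}
\phi\rho_i(w)\phi^{-1}=\rho_i(\phi(w))\qquad\text{and}\qquad\phi\lambda_i(w)\phi^{-1}=\lambda_i(\phi(w)).
\end{equation}
For $|I|\ge3$ we have $\Gamma_I=\SAut(F_I)$; see \cite{Ger}. This group is transitive on the primitive elements of $F_I$, that is, on the elements that belong to some basis. A word in which some generator occurs exactly once is primitive.

A \emph{signed permutation} is an automorphism that permutes $\{x_1^{\pm1},\dots,x_n^{\pm1}\}$. Conjugation by it carries the four moves with a given target and multiplier onto the four moves with the permuted target and multiplier. The signed permutations act transitively on $\calN_n$ in this way.

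\subsection{Spectral Gaps}

\begin{theorem}[Kaluba, Kielak, Nowak \cite{KKN}]\label{thm:KKN}
There is $c>0$ such that $\mu_k\ge ck$ for all $k\ge7$.
\end{theorem}

Consequently, if $|I|=k\ge7$, then every vector $\xi$ in a representation of $\Gamma_I$ satisfies
\begin{equation}\label{eq:KKN}
\|\xi-P_I\xi\|^2\le\frac Ck\langle\Delta_I\xi,\xi\rangle\qquad\text{and}\qquad\|\xi-P_I\xi\|\le C\sqrt k\,\max_s\|s\xi-\xi\|,
\end{equation}
where $s$ runs over the moves in $\Gamma_I$. The next lemma is a standard symmetrization; compare \cite{PZ}.

\begin{lemma}[Gap and Kazhdan constant]\label{lem:sym}
We have $\kappa_n^2=\mu_n/(2n(n-1))$.
\end{lemma}

\begin{proof}
The mean of $\|s\xi-\xi\|^2$ over $s\in\calN_n$ is $\langle\Delta\xi,\xi\rangle/(2n(n-1))$, which gives one inequality. For the other, form the direct sum of the twists of $\pi$ by all signed permutations, and take the normalized diagonal copy of $\xi$. Its squared displacement under every move equals that mean.
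\end{proof}

\subsection{Means of Random Vectors}

\begin{lemma}[One typical distance]\label{lem:means}
Let $\alpha,\alpha',\beta,\beta'$ be independent random vectors in a Hilbert space, each taking finitely many values, with $\alpha'$ distributed as $\alpha$ and $\beta'$ as $\beta$. Suppose that each of $\|\alpha-\alpha'\|$, $\|\beta-\beta'\|$ and $\|\alpha-\beta\|$ is always at most $L$, and equals a common number $d\le L$ with probability at least $1-p$. Then $\|\bE\alpha-\bE\beta\|^2\le2pL^2$.
\end{lemma}

\begin{proof}
Expanding the squares gives
$$\|\bE\alpha-\bE\beta\|^2=\bE\|\alpha-\beta\|^2-\tfrac12\bE\|\alpha-\alpha'\|^2-\tfrac12\bE\|\beta-\beta'\|^2,$$
and each expectation on the right is within $pL^2$ of $d^2$.
\end{proof}

\section{Almost Commuting Projections}\label{sec:squares}

\subsection{Adding One Generator}\label{sec:one}

Fix $I\subset[n]$ with $k=|I|\ge3$, fix $i\notin I$, and put $t=x_i$. Up to inverses, the moves that connect $i$ to $I$ fall into three families:
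$$\sR=\{\rho_{ib}:b\in I\},\qquad\sL=\{\lambda_{ib}:b\in I\},\qquad\sC=\{\rho_{bi},\lambda_{bi}:b\in I\}.$$
For $U\subset\{\sR,\sL,\sC\}$, let $G_U$ be generated by the moves in $\Gamma_I$ and the moves in the families of $U$. We refer to these as the generators of $G_U$, and we let $Q_U$ be the projection onto the $G_U$-fixed vectors. Thus $Q_\emptyset=P_I$ and $Q_{\sR\sL\sC}=P_{I+i}$. For $S,B\subset I$ and a family $\sF$, define
$$g_\sR(S)=\rho_i(w_S),\qquad g_\sL(S)=\lambda_i(w_S),\qquad g_\sC(S)=\prod_{b\in S}\rho_{bi},\qquad T_\sF^B=2^{-|B|}\sum_{S\subset B}\pi(g_\sF(S)).$$

\begin{lemma}[Conjugacy classes]\label{lem:conj}
Fix a family $\sF$ and write $g=g_\sF$.
\begin{enumerate}[i)]
\item The elements $g(S)$ with $S\ne\emptyset$ are conjugate to each other under $\Gamma_I$. Each move in $\sF$, or its inverse, is conjugate to them under $\Gamma_I$.
\item Consider the elements $g(S')^{-1}s\,g(S)$, where neither of $S,S'$ contains the other, and $s$ is either the identity or a move in $\sF$ with no index in $S\cup S'$. All of them are conjugate to each other under $\Gamma_I$.
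\end{enumerate}
\end{lemma}

\begin{proof}
For $\sF=\sR$, all the elements in question have the form $\rho_i(w)$, where $w\in F_I$ is a word in which some generator occurs exactly once. So $w$ is primitive and (\ref{eq:conj}) applies. The case $\sF=\sL$ is the same.

Let $\sF=\sC$ and let $\phi$ be an element as in ii). It fixes the generators outside $I$. Choose $p\in S\setminus S'$ and $q\in S'\setminus S$, so that $\phi(x_p)=x_pt$ and $\phi(x_q)=x_qt^{-1}$. For any other $b\in I$, the element $\phi(x_b)$ is one of
$$x_b,\quad x_bt,\quad x_bt^{-1},\quad tx_b,$$
and accordingly $\phi$ fixes
$$x_b,\quad x_bx_p^{-1},\quad x_bx_q^{-1},\quad x_qx_b.$$
Hence $F_I$ has a basis $y_1,\dots,y_k$ with $\phi(y_1)=y_1t$, $\phi(y_2)=y_2t^{-1}$, and $\phi(y_l)=y_l$ for $l\ge3$. After inverting $y_3$ if necessary, this basis is the image of the standard one under an element of $\Gamma_I$. This proves ii). The same argument with $p$ alone proves the first claim of i). For the second claim, note that $\lambda_{bi}^{-1}$ sends $x_b^{-1}$ to $x_b^{-1}t$.
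\end{proof}

\begin{proposition}[Averaging is almost a projection]\label{prop:avg}
Let $\sF\notin U$.
\begin{enumerate}[i)]
\item For every $B\subset I$ we have $\|T_\sF^BQ_U-Q_{U+\sF}\|\le Ce^{-c|B|}$.
\item If $k$ exceeds an absolute constant, then every $G_U$-fixed vector $\eta$ satisfies
$$\|\eta-Q_{U+\sF}\eta\|\le2\delta(\eta),\qquad\text{where}\quad\delta(\eta):=\max_{s\in\sF}\|s\eta-\eta\|.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By enlarging $C$ we may assume that $k$ is large. Let $\eta$ be fixed by $G_U$, and write $\delta=\delta(\eta)$, $g=g_\sF$ and $T^B=T^B_\sF$.

\medskip
\noindent\emph{Step 1: Comparing averages.} Let $B,B'\subset I$ have size at least $m$, and let $s$ be the identity or a move in $\sF$ with no index in $B\cup B'$. We claim that
\begin{equation}\label{eq:compare}
\|sT^B\eta-T^{B'}\eta\|\le Ce^{-cm}\delta.
\end{equation}
Take $\alpha=s\,g(S)\eta$ and $\beta=g(S')\eta$, with $S\subset B$ and $S'\subset B'$ uniformly random. By Lemma \ref{lem:conj} i), these vectors are always within $2\delta$ of $\eta$. Two independent uniform subsets, each drawn from $B$ or from $B'$, are nested with probability at most $2(3/4)^m$. When they are not nested, Lemma \ref{lem:conj} ii) shows that the distance between the corresponding vectors takes one fixed value. Lemma \ref{lem:means} with $L=4\delta$ now gives (\ref{eq:compare}).

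\medskip
\noindent\emph{Step 2: The average is almost invariant.} Put $\zeta=T^I\eta$. We claim that every generator $s$ of $G_{U+\sF}$ satisfies
\begin{equation}\label{eq:almost}
\|s\zeta-\zeta\|\le Ce^{-ck}\delta.
\end{equation}
Let $B$ be obtained from $I$ by removing the indices of $s$. By (\ref{eq:compare}) we may replace $\zeta$ with $T^B\eta$, and if $s\in\sF$ a second use of (\ref{eq:compare}) finishes the proof.

Suppose then that $s$ is a generator of $G_U$. If $g(S)^{-1}s\,g(S)\in G_U$ for all $S\subset B$, then $s$ fixes $T^B\eta$. This happens in the following cases.
\begin{itemize}
\item If $s\in\Gamma_I$, or if $\sF$ is one of $\sR,\sL$ and $s$ lies in the other, then $s$ commutes with $g(S)$.
\item If $\sF\in\{\sR,\sL\}$ and $s\in\sC$ has target $a$, then by (\ref{eq:conj}) the conjugate is $\rho_a(w)$ or $\lambda_a(w)$ with $w=g(S)^{-1}(t)$. This lies in $G_\sC\subset G_U$.
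\item If $\sF=\sC$ and $s=\rho_{ia}$, then the conjugate sends $t$ to $tx_a$, and $x_b$ to $x_bx_a$ for $b\in S$. So it equals $s\prod_{b\in S}\rho_{ba}$.
\end{itemize}
The remaining case is $\sF=\sC$ and $s=\lambda_{ia}$. Here $g(S)s\,g(S)^{-1}=s\prod_{b\in S}\rho_{ba}^{-1}$, so $s$ fixes $T^*\eta$, where $T=T^B$. The moves $\rho_{bi}$ commute with each other, so $T$ is normal and
$$\|(\rho_{bi}-1)T^*\eta\|=\|(\rho_{bi}-1)T\eta\|\le Ce^{-ck}\delta\qquad(b\in I).$$
The inequality uses (\ref{eq:compare}) and the case $s\in\sF$ of (\ref{eq:almost}). It follows that $T\eta$ and $T^*\eta$ are both within $Cke^{-ck}\delta$ of $T^*T\eta=TT^*\eta$. This proves (\ref{eq:almost}), with new constants.

\medskip
\noindent\emph{Step 3: From almost invariant to invariant.} We prove the proposition by induction on $|U|$, together with the statement that every vector $\xi$ satisfies
\begin{equation}\label{eq:KU}
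\|\xi-Q_U\xi\|\le C\sqrt k\,\max\{\|s\xi-\xi\|:s\text{ a generator of }G_U\}.
\end{equation}
For $U=\emptyset$ this is (\ref{eq:KKN}). Assume it for $U$, and let $\eta_1=Q_U\zeta$. By (\ref{eq:almost}) and (\ref{eq:KU}),
$$\delta(\eta_1)\le C\sqrt k\,e^{-ck}\delta\le\delta/2.$$
Also $\|\eta_1-\eta\|\le\|\zeta-\eta\|\le\delta$, by Lemma \ref{lem:conj} i). Repeating the construction gives a sequence that converges to a $G_{U+\sF}$-fixed vector within $2\delta$ of $\eta$. This proves ii). Applying ii) to $Q_U\xi$ gives (\ref{eq:KU}) for $U+\sF$. The induction has at most three steps, so the constants remain absolute.

Finally $Q_{U+\sF}\zeta=Q_{U+\sF}\eta$. So (\ref{eq:almost}) and (\ref{eq:KU}) for $U+\sF$ give $\|\zeta-Q_{U+\sF}\eta\|\le Ce^{-ck}\delta$. Combining this with (\ref{eq:compare}) for $B'=I$ and with $\delta\le2\|\eta\|$ proves i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squares}]
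Let $B=I\cap J$. We may assume that $I\not\subset J$ and $|B|\ge3$. For $i\in I\setminus J$, let $T_i=T^B_\sC T^B_\sL T^B_\sR$ be formed with the index $i$. This is an average of elements of $\Gamma_I$, so $\|T_i\|\le1$ and $P_IT_i=P_I$. If $J'\supset B$ and $i\notin J'$, then three uses of Proposition \ref{prop:avg} i), with $J'$ in place of $I$, give
$$\|T_iP_{J'}-P_{J'+i}\|\le Ce^{-c|B|}.$$
Add the elements of $I\setminus J$ to $J$ one at a time, and then multiply on the left by $P_I$.
\end{proof}

\subsection{Vectors That Depend on One Generator}\label{sec:two}

Let $|K|=k\ge5$ and consider a representation of $\Gamma_K$ without nonzero invariant vectors. For $i\in K$, put $E_i=P_{K-i}$ and let $\calH_i$ be its range. Two subspaces of $\calH_i$ will be important:
$$V_i=\{\text{vectors fixed by all moves with target}\ne i\},$$
$$V_i'=\{\text{vectors fixed by all moves with multiplier}\ne i\}.$$
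In the notation of Section \ref{sec:one} with $I=K-i$, they are the ranges of $Q_\sC$ and $Q_{\sR\sL}$. In the next lemma and its proof, $\approx$ and $\gtrsim$ allow an error of $Ce^{-ck}$, scaled by the norms of the vectors involved.

\begin{lemma}[Two generators]\label{lem:two}
Let $i,j\in K$ be distinct.
\begin{enumerate}[i)]
\item $E_jE_i\approx0$ and $E_j\Delta_{ij}E_i\approx0$.
\item If $u\in V_i$, $v\in V_i'$ and $\phi\in\Gamma_{\{i,j\}}$, then $\langle\phi u,v\rangle\approx0$.
\item If $u\in V_i$ and $v\in V_i'$, then $(1-E_i)\Delta_{ij}u\approx-A_{ij}u$ and $(1-E_i)\Delta_{ij}v\approx-A_{ji}v$.
\item Let $w\in\calH_i$ have projections $u$ onto $V_i$ and $v$ onto $V_i'$. Then
$$\langle\Delta_{ij}w,w\rangle\gtrsim4\|w\|^2+2\|w-u-v\|^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=K\setminus\{i,j\}$, and recall that $P_K=0$.

i) The first claim is a case of Theorem \ref{thm:squares}. For the second, it suffices to show that $E_jsE_i\approx0$ when $s$ has target $i$ and multiplier $j$. The other moves are handled by exchanging $i$ and $j$ and taking adjoints. Form $T=T^B_\sC$ and $Q=Q_\sC$ with the index $j$ and the set $K-j$. The moves $\rho_{bj}$ with $b\in B$ commute with $s$ and lie in $\Gamma_{K-i}$, so $T^*sE_i=sE_i$. Also $Qs=Q$. By Proposition \ref{prop:avg},
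$$E_jsE_i=E_jT^*sE_i\approx QsE_i=QE_jE_i\approx0.$$

From now on the families are formed with the index $i$ and the set $I=K-i$.

ii) For $b\in B$, the element $\phi^{-1}\rho_{bi}\phi=\rho_b(\phi^{-1}(x_i))$ fixes $u$. So $\rho_{bi}$ fixes $\phi u$, and $\langle\phi u,v\rangle=\langle\phi u,T^B_\sC v\rangle$. But $T^B_\sC v\approx Q_{\sR\sL\sC}v=0$.

iii) By Lemma \ref{lem:conj} i), for each $s\in\sF$ one of the operators $E_is^{\pm1}E_i$ is within $2^{2-k}$ of $E_iT^I_\sF E_i\approx Q_\sF$. Since $Q_\sF$ is self-adjoint, both are close to $Q_\sF$. Therefore
\begin{equation}\label{eq:compress}
E_iA_{ij}E_i\approx2Q_\sR+2Q_\sL\qquad\text{and}\qquad E_iA_{ji}E_i\approx4Q_\sC.
\end{equation}
The group $G_{\sR\sC}$ contains $\rho_{ji}\rho_{ij}^{-1}\lambda_{ji}$, which is the signed permutation $x_j\mapsto x_i$, $x_i\mapsto x_j^{-1}$. Conjugating the moves of $\Gamma_I$ by it produces a move in $\sL$. Hence $G_{\sR\sC}=\Gamma_K$, and by symmetry $G_{\sL\sC}=\Gamma_K$. Since $Q_\sC Q_\sR=Q_\sC T^I_\sC Q_\sR$, and likewise for $\sL$, Proposition \ref{prop:avg} gives
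\begin{equation}\label{eq:orth}
Q_\sC Q_\sR\approx0\qquad\text{and}\qquad Q_\sC Q_\sL\approx0.
\end{equation}
Now $\Delta_{ij}u=4u-A_{ij}u$ and $\Delta_{ij}v=4v-A_{ji}v$. By (\ref{eq:compress}) and (\ref{eq:orth}), $E_iA_{ij}u\approx0$ and $E_iA_{ji}v\approx0$.

iv) The groups $\rho_i(F_I)$ and $\lambda_i(F_I)$ commute and are normalized by $\Gamma_I$. So $Q_\sR$ and $Q_\sL$ commute, with product $Q_{\sR\sL}$, and $Q'=Q_\sR+Q_\sL-Q_{\sR\sL}$ is a projection. By (\ref{eq:orth}) we have $\|Q'+Q_\sC\|\le1+\|Q_\sC Q'\|\approx1$. So on $\calH_i$, (\ref{eq:compress}) gives
$$E_i\Delta_{ij}E_i\approx8-2(Q'+Q_\sC)-2(Q_{\sR\sL}+Q_\sC)\gtrsim4+2(1-Q_{\sR\sL}-Q_\sC).$$
Finally, $\|w\|^2-\|u\|^2-\|v\|^2\approx\|w-u-v\|^2$ by ii).
\end{proof}

\section{Vectors That Depend on Several Generators}\label{sec:energy}

By Lemma \ref{lem:two} iv), dependence on one generator contributes at least about $4n$ to $\langle\Delta\xi,\xi\rangle$. We now show that dependence on two or more contributes at least twice as much.

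\begin{theorem}[The second level]\label{thm:energy}
If $P_{[n]-i}\xi=0$ for all $i\in[n]$, then $\langle\Delta\xi,\xi\rangle\ge(8-o(1))\,n\,\|\xi\|^2$.
\end{theorem}

\begin{proof}
We may assume that $\|\xi\|=1$ and $\langle\Delta\xi,\xi\rangle\le8n$. Let $m=\lceil\sqrt n\rceil$, so that $e^{-cm}$ is negligible. Let $p_\ell$ be the mean of $\|P_I\xi\|^2$ over the sets $I$ of size $\ell$, and put $d_\ell=p_\ell-p_{\ell+1}\ge0$. The mean of $\Delta_I$ over these sets is $\frac{\ell(\ell-1)}{n(n-1)}\Delta$, so (\ref{eq:KKN}) gives
\begin{equation}\label{eq:p}
1-p_\ell\le C\ell/n\qquad(\ell\ge7).
\end{equation}

\medskip
\noindent\emph{Step 1: First differences.} We claim that
\begin{equation}\label{eq:d}
d_\ell\ge(2-o(1))/n\qquad(m\le\ell\le3m).
\end{equation}
Fix $I$ of size $\ell$, and put $r=n-\ell$, $\eta=P_I\xi$ and $M=\frac1r\sum_{i\notin I}P_{I+i}$. Fix $a>1$ and let $N=\lceil ar\log r\rceil$. Let $J$ be obtained by adding to $I$ a sequence of $N$ independent uniform elements of $[n]\setminus I$. By $N$ uses of Theorem \ref{thm:squares}, the norm of $M^N-\bE P_J$ is negligible.

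By hypothesis, $P_J\eta=P_J\xi=0$ unless $J$ misses at least two indices. That event has probability at most $r^2(1-2/r)^N\le r^{2-2a}$. So $\langle M^N\eta,\eta\rangle\le2r^{2-2a}\|\eta\|^2$ for large $n$. Since $M\ge0$, Jensen's inequality gives
$$\langle M\eta,\eta\rangle\le(2r^{2-2a})^{1/N}\|\eta\|^2=\Big(1-\frac{2-2/a-o(1)}n\Big)\|\eta\|^2.$$
On averaging over $I$, the left side becomes $p_{\ell+1}$, and $\|\eta\|^2$ becomes $p_\ell=1-o(1)$. As $a$ is arbitrary, (\ref{eq:d}) follows.

\medskip
\noindent\emph{Step 2: A small second difference.} By (\ref{eq:p}) we have $d_m+\dots+d_{2m-1}\le Cm/n$, so $d_{\ell_0}\le C/n$ for some $\ell_0\in[m,2m)$. The differences $d_\ell-d_{\ell+1}$ with $\ell_0\le\ell<\ell_0+m$ sum to at most $d_{\ell_0}$. We may therefore fix $\ell\in[m,3m)$ with
$$d_\ell-d_{\ell+1}\le C/(mn).$$

\medskip
\noindent\emph{Step 3: The contribution of one pair.} Choose uniformly a set $I$ of size $\ell$ and distinct $i,j\notin I$. Put $K=I+i+j$ and
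$$\zeta_i=(P_{K-i}-P_K)\xi,\qquad\zeta_j=(P_{K-j}-P_K)\xi,\qquad\zeta=(P_I-P_K)\xi-\zeta_i-\zeta_j.$$
Then $\bE\|\zeta_i\|^2=\bE\|\zeta_j\|^2=d_{\ell+1}$, and
$$\|\zeta\|^2=\|(P_I-P_K)\xi\|^2-\|\zeta_i\|^2-\|\zeta_j\|^2+2\,\mathrm{Re}\langle\zeta_i,\zeta_j\rangle.$$
Apply Lemma \ref{lem:two} i) and iv) to the representation of $\Gamma_K$ on the kernel of $P_K$. Up to negligible errors, we obtain
$$\bE\|\zeta\|^2=d_\ell-d_{\ell+1}\qquad\text{and}\qquad\bE\|\Delta_{ij}^{1/2}(\zeta_i+\zeta_j)\|^2\ge8d_{\ell+1}.$$
The first quantity is $o(1/n)$ by Step 2, and the second is at least $(16-o(1))/n$ by Step 1. The operator $\Delta_{ij}$ commutes with $P_I$ and annihilates $P_K\xi$, so
$$\|\Delta_{ij}^{1/2}\xi\|\ge\|\Delta_{ij}^{1/2}P_I\xi\|\ge\|\Delta_{ij}^{1/2}(\zeta_i+\zeta_j)\|-4\|\zeta\|.$$
Minkowski's inequality gives $\bE\langle\Delta_{ij}\xi,\xi\rangle\ge(16-o(1))/n$. Multiplying by $\binom n2$ finishes the proof.
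\end{proof}

\section{Rigidity of the Binary Representation}\label{sec:rigidity}

From now on we use the spaces $\calH_i$, $V_i$ and $V_i'$ of Section \ref{sec:two} with $K=[n]$. For $\eta\in V_i$, let $\osc(\eta)$ be the diameter of the set of images of $\eta$ under the four moves with target $i$ and multiplier $j$. For $\eta\in V_i'$, define it in the same way using target $j$ and multiplier $i$. Conjugating by $\Gamma_{[n]-i}$ shows that the choice of $j\ne i$ does not matter. The four moves agree modulo $2$, so $\osc$ vanishes in $\pi_2$. This section proves a converse.

\begin{theorem}[Uniform rigidity]\label{thm:rigid}
There is $\delta_0\in(0,1)$ such that the following holds for all large $n$. If $\pi$ contains neither the trivial representation nor $\pi_2$, then $\osc(\eta)\ge\delta_0\|\eta\|$ for every $\eta$ in $V_i$ or $V_i'$.
\end{theorem}

\subsection{Almost Equivariant Families}

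Let $\calX_k$ be the set of nonempty subsets of $[k]$. We use two actions of $\Gamma_{[k]}$ on it. Consider a move with target $i$ and multiplier $j$.
\begin{itemize}
\item In the \emph{first action}, it replaces $X$ by $X\triangle\{j\}$ if $i\in X$, and fixes $X$ otherwise.
\item In the \emph{second action}, it replaces $X$ by $X\triangle\{i\}$ if $j\in X$, and fixes $X$ otherwise.
\end{itemize}
These are the actions on the nonzero elements of $\bF_2^k$ and of its dual. By the Fourier transform, $\ell^2(\calX_n)\cong1\oplus\pi_2$ for both. We use the first action for vectors in $V_1$ and the second for vectors in $V_1'$.

\begin{lemma}[Polynomial error]\label{lem:family}
Let $\eta$ belong to $V_1$ or $V_1'$, and let $3\le k\le n$. There are vectors $(\eta_X)_{X\in\calX_k}$ with $\eta_{\{1\}}=\eta$ such that every move $s\in\Gamma_{[k]}$ and every $X\in\calX_k$ satisfy
$$\|s\eta_X-\eta_{sX}\|\le Ck^2\osc(\eta).$$
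\end{lemma}

\begin{proof}
Write $\delta=\osc(\eta)$. Let $\eta_p$ be the image of $\eta$ under a signed permutation in $\Gamma$ that sends $x_1$ to $x_p$. Two such permutations differ by an element of $\Gamma_{[n]-1}$, so $\eta_p$ is well defined. It lies in $V_p$ or $V_p'$ respectively, and $\osc(\eta_p)=\delta$. For $p\ne q$ we have $\eta_q=\sigma_{pq}\eta_p$, where $\sigma_{pq}$ sends $x_p$ to $x_q$ and $x_q$ to $x_p^{-1}$.

In each case we define automorphisms $g_{X,p}$ for $p\in X$ and put $\eta_X=g_{X,p}\eta_p$. This is independent of $p$ provided that
$$\psi:=g_{X,p}^{-1}\,g_{X,q}\,\sigma_{pq}$$
fixes $\eta_p$ for all distinct $p,q\in X$. Below, $i$ denotes the target of $s$.

\medskip
\noindent\emph{Case 1: $\eta\in V_1$.} Let $g_{X,p}$ send $x_p$ to $w_X$ and fix the other generators. Write $w_X=w'x_pw''$. Then $\psi$ fixes every generator except $x_q$, which it sends to $w''x_p^{-1}w'$. This word contains $x_q$ once, with exponent one. So $\psi$ is a product of moves with target $q$, and it fixes $\eta_p$.

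If $i\notin X$, then (\ref{eq:conj}) shows that $g_{X,p}^{-1}s\,g_{X,p}$ is a product of moves with target $i$. Hence $s\eta_X=\eta_X=\eta_{sX}$.

If $i\in X$, then also $i\in sX$, and we must bound $\|\phi\eta_i-\eta_i\|$ for $\phi=g_{sX,i}^{-1}s\,g_{X,i}$. This is a product of at most $2k$ moves with target $i$, in which each multiplier is used an even number of times. The moves $\lambda_{ib}$ commute with the moves $\rho_{ib'}$. So we may bring the rightmost factor of the form $\lambda_{ib}^{\pm1}$ next to $\eta_i$ and replace it by $\rho_{ib}$, at a cost of at most $\delta$. Repeating this gives
$$\|\phi\eta_i-\rho_i(w)\eta_i\|\le2k\delta,$$
where $w$ has length at most $2k$ and contains each generator an even number of times. Sort the letters of $w$ by adjacent transpositions, and use the identity
$$aba^{-1}b^{-1}=a^2(a^{-1}b)^2b^{-2}.$$
Since conjugates of primitive elements are primitive, this writes $w$ as a product of at most $Ck^2$ squares of primitive elements of $F_{[n]-i}$. For such a primitive element $y$, the automorphism $\rho_i(y^2)$ is conjugate to some $\rho_{ib}^2$ under $\Gamma_{[n]-i}$, so it displaces $\eta_i$ by at most $\delta$. The bound follows.

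\medskip
\noindent\emph{Case 2: $\eta\in V_1'$.} Let $g_{X,p}=\prod_{b\in X-p}\rho_{bp}^{-1}$. Then $\psi$ sends $x_p$ to $x_qx_p$, sends $x_b$ to $x_bx_q^{-1}$ for $b\in X\setminus\{p,q\}$, and fixes the other generators. So $\psi$ is a product of moves with multiplier $q$, and it fixes $\eta_p$.

If $X=\{i\}$, then $s$ fixes both $X$ and $\eta_X$. Otherwise choose $p\in X-i$, note that $p\in sX$, and put $\phi=g_{sX,p}^{-1}s\,g_{X,p}$. This automorphism fixes every generator except $x_i$, which it multiplies by at most four letters. So it is a product of at most four moves with target $i$. An even number of them have multiplier $p$, because $\phi$ fixes $\{p\}$ in the second action.

Put $\eta^+=\rho_{ip}\eta_p$. A move $s'$ with target $i$ and multiplier $p$ exchanges $\eta_p$ and $\eta^+$ up to an error $\delta$, since $s'\eta_p$ and $s'^{-1}\eta_p$ are both within $\delta$ of $\eta^+$. A move with target $i$ and another multiplier fixes $\eta_p$. It also commutes with $\rho_{ip}$ or with $\lambda_{ip}$, so it fixes a vector within $\delta$ of $\eta^+$, and displaces $\eta^+$ by at most $2\delta$. Hence $\|\phi\eta_p-\eta_p\|\le8\delta$.
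\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

We may take $i=1$. Let $V$ be the one of $V_1,V_1'$ under consideration, let $Q$ be the projection onto it, and let $\eta\in V$ have $\osc(\eta)=\delta$. Among the eight moves with indices $1$ and $2$, four fix $V$ and the other four define $\osc$. Let $\Sigma\subset\Gamma_{\{1,2\}}$ consist of the first four, together with the quotients $s^{-1}s'$ of the last four. Every element of $\Sigma$ fixes $\{1\}$ in the relevant action.

Let $k\ge7$ be a constant, to be chosen in Step 2. The idea is that correcting $\eta$ in rank $k$ costs a power of $k$, whereas returning to rank $n$ gains a factor exponential in $k$.

\medskip
\noindent\emph{Step 1: Correction in rank $k$.} View the family of Lemma \ref{lem:family} as a vector in $\ell^2(\calX_k)\otimes\calH$, where $\calX_k$ carries the uniform probability measure. Every move in $\Gamma_{[k]}$ displaces it by at most $Ck^2\delta$. By (\ref{eq:KKN}) there is an exactly equivariant family $(\tilde\eta_X)$ with $\|\tilde\eta_X-\eta_X\|\le Ck^{5/2}\delta$ for at least one $X$. At most $k$ moves lead from this $X$ to $\{1\}$, and each increases the error by at most $Ck^2\delta$. So $\tilde\eta:=\tilde\eta_{\{1\}}$ satisfies
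$$\|\tilde\eta-\eta\|\le Ck^3\delta,$$
and it is fixed by $\Sigma$ and by $\Gamma_{[k]-1}$.

\medskip
\noindent\emph{Step 2: Return to rank $n$.} Put $\eta'=P_{[n]-1}\tilde\eta$ and $\eta''=P_{[n]\setminus\{1,2\}}\tilde\eta$. The vector $\eta''$ is fixed by $\Sigma$, because $\Sigma$ commutes with $\Gamma_{[n]\setminus\{1,2\}}$. Both projections fix $\eta$, so Theorem \ref{thm:squares}, after taking adjoints, gives
$$\|\eta''-\eta'\|=\big\|\big(P_{[n]\setminus\{1,2\}}P_{[k]-1}-P_{[n]-1}\big)(\tilde\eta-\eta)\big\|\le Ck^3e^{-ck}\delta.$$
Thus $\Sigma$ displaces $\eta'\in\calH_1$ by at most $Ck^3e^{-ck}\delta$. Apply Proposition \ref{prop:avg} ii) with $U=\emptyset$, taking $\sF=\sC$ if $V=V_1$, and taking both $\sF=\sR$ and $\sF=\sL$ if $V=V_1'$. It shows that $\|\eta'-Q\eta'\|\le Ck^3e^{-ck}\delta$. So $\eta^{(1)}:=Q\eta'=Q\tilde\eta$ satisfies
$$\osc(\eta^{(1)})\le Ck^3e^{-ck}\delta\qquad\text{and}\qquad\|\eta^{(1)}-\eta\|\le Ck^3\delta.$$
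Fix $k$, independently of $n$, so that the first bound is at most $\delta/2$.

\medskip
\noindent\emph{Step 3: Iteration.} Repeating the construction gives a limit $\eta^{(\infty)}\in V$ with $\osc(\eta^{(\infty)})=0$ and $\|\eta^{(\infty)}-\eta\|\le C\delta$. Lemma \ref{lem:family} in rank $n$ then provides an intertwiner $\ell^2(\calX_n)\to\calH$ whose range contains $\eta^{(\infty)}$. By the hypothesis on $\pi$, this intertwiner is zero. Hence $\|\eta\|\le C\delta$. \qed

\section{The Bottom of the Spectrum}\label{sec:bottom}

\subsection{A Second Order Bound}

Let $\pi$ have no nonzero invariant vectors, and let $n$ be large. By Lemma \ref{lem:two} i), the spaces $\calH_i$ are pairwise orthogonal up to negligible errors. So their sum $W$ is direct and closed, and every vector has a unique decomposition
$$\xi=w+z,\qquad w=\sum_iw_i,\qquad w_i\in\calH_i,\qquad z\perp W.$$
Let $u_i$ and $v_i$ be the projections of $w_i$ onto $V_i$ and $V_i'$, and put
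$$r_i=w_i-u_i-v_i,\qquad Y_{ij}=(1-E_i)\Delta_{ij}E_i,\qquad y_{ij}=Y_{ij}w_i+Y_{ji}w_j.$$
In this section negligible errors are measured relative to the size of $w$.

\begin{proposition}\label{prop:second}
For $0\le b\le9$,
$$\big\langle(\Delta-4(n-1)+b)\xi,\xi\big\rangle\ge\sum_i\Big((b-o(1))\|w_i\|^2+2(n-1)\|r_i\|^2\Big)-\frac1{4n}\sum_{i<j}\|y_{ij}\|^2.$$
\end{proposition}

\begin{proof}
The operator $\Delta_{ij}$ annihilates $w_l$ for $l\notin\{i,j\}$. So Lemma \ref{lem:two} i) and iv) give, up to negligible errors,
$$\|w\|^2=\sum_i\|w_i\|^2\qquad\text{and}\qquad\langle\Delta w,w\rangle\ge(n-1)\sum_i\big(4\|w_i\|^2+2\|r_i\|^2\big).$$
Since $z\perp W$, we have $\langle\Delta w,z\rangle=\langle y,z\rangle$ with $y=\sum_{i<j}y_{ij}$. By Theorem \ref{thm:energy}, the terms involving $z$ contribute at least
$$(4-o(1))\,n\,\|z\|^2-2\|y\|\|z\|\ge-\frac{1+o(1)}{4n}\|y\|^2.$$
The vector $y_{ij}$ is fixed by $\Gamma_{[n]\setminus\{i,j\}}$, and both $E_iy_{ij}$ and $E_jy_{ij}$ are negligible by Lemma \ref{lem:two} i). If $\{k,l\}\ne\{i,j\}$, then by Theorem \ref{thm:squares} the product $P_{[n]\setminus\{k,l\}}P_{[n]\setminus\{i,j\}}$ differs negligibly from one of $E_i$, $E_j$ and $0$. Hence $\langle y_{ij},y_{kl}\rangle$ is negligible, and $\|y\|^2=\sum_{i<j}\|y_{ij}\|^2$ up to a negligible error. This sum is at most $Cn\sum_i\|w_i\|^2$, so the factor $1+o(1)$ can be absorbed into the coefficient of $\|w_i\|^2$.
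\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\pi$ have no nonzero invariant vectors, and let $\delta\in[0,1)$ be such that $\osc(\eta)\ge\delta\|\eta\|$ on all the spaces $V_i$ and $V_i'$. Any four vectors satisfy
$$\Big\|\sum_az_a\Big\|^2=4\sum_a\|z_a\|^2-\sum_{a<a'}\|z_a-z_{a'}\|^2.$$
Hence $\|A_{ij}u_i\|^2\le(16-\delta^2)\|u_i\|^2$ and $\|A_{ji}v_i\|^2\le(16-\delta^2)\|v_i\|^2$. By Lemma \ref{lem:two} ii), both $\langle u_i,v_i\rangle$ and $\langle A_{ij}u_i,A_{ji}v_i\rangle$ are negligible. Lemma \ref{lem:two} iii) therefore gives
$$\|Y_{ij}w_i\|\le\big(\sqrt{16-\delta^2}+o(1)\big)\|w_i\|+16\|r_i\|.$$
Since $\|y_{ij}\|^2\le2\|Y_{ij}w_i\|^2+2\|Y_{ji}w_j\|^2$, it follows that
\begin{align*}
\frac1{4n}\sum_{i<j}\|y_{ij}\|^2&\le\frac12\sum_i\Big(\big(\sqrt{16-\delta^2}+o(1)\big)\|w_i\|+16\|r_i\|\Big)^2\\
&\le\sum_i\Big(\big(8-\tfrac12\delta^2+o(1)\big)\|w_i\|^2+n\|r_i\|^2\Big).
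\end{align*}
By Proposition \ref{prop:second},
\begin{equation}\label{eq:lower}
\pi(\Delta)\ge4(n-3)+\tfrac12\delta^2-o(1).
\end{equation}
If $\pi$ does not contain $\pi_2$, then Theorem \ref{thm:rigid} allows $\delta=\delta_0$. We may thus take $\varepsilon_0=\delta_0^2/4$.
\end{proof}

\subsection{The Spectrum in the Binary Representation}

Call a function on $\bF_2^n\setminus\{0\}$ \emph{radial} if it is invariant under permutations of the coordinates. The operator $\Delta$ preserves the radial functions and their orthogonal complement.

\begin{lemma}[Radial functions]\label{lem:radial}
The least eigenvalue of $\Delta$ on radial functions of mean zero is $4\theta_n$. Moreover $\theta_n<n-3$ for $n\ge25$.
\end{lemma}

\begin{proof}
From a vector of Hamming weight $k$, there are $4k(n-k)$ moves that raise the weight by one and $4k(k-1)$ that lower it by one. The other moves fix the vector. Let $f$ take the value $a_k\binom nk^{-1/2}$ on vectors of weight $k$. Then $\|f\|=\|a\|$ and
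$$\langle\Delta f,f\rangle=4\sum_{k=1}^{n-1}\Big|\sqrt{k(n-k)}\,a_k-\sqrt{k(k+1)}\,a_{k+1}\Big|^2=:4\|Da\|^2.$$
The $(n-1)\times n$ matrix $D$ has full rank, its kernel corresponds to the constant functions, and $DD^*=J_n$. So the nonzero eigenvalues of $D^*D$ are the eigenvalues of $J_n$.

The upper left $3\times3$ block of $J_n-(n-3)$ has diagonal entries $4$, $n+5$ and $2n+6$. The squares of its entries next to the diagonal are $4(n-2)$ and $18(n-3)$. Its determinant is $16(24-n)$, which is negative for $n\ge25$.
\end{proof}

\begin{lemma}[Other functions]\label{lem:nonradial}
For large $n$, we have $\Delta\ge4n-9$ on the orthogonal complement of the radial functions.
\end{lemma}

\begin{proof}
Let $e_i$ be the standard basis vectors of $\bF_2^n$, and let $\chi_i$ be the character given by the $i$th coordinate. Write $[f]$ for the function $f$ centered and normalized. The group $\Gamma_{[n]-i}$ has three orbits on nonzero vectors. So in $\pi_2$ the space $\calH_i$ has the basis $[1_{e_i}]\in V_i$, $[\chi_i]\in V_i'$, and we may write
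$$w_i=\alpha_i[1_{e_i}]+\beta_i[\chi_i].$$
If $\xi$ is orthogonal to the radial functions, then its average over the coordinate permutations vanishes, and so does that of $w$. Thus $\sum_i\alpha_i=\sum_i\beta_i=0$. Up to negligible errors, Lemma \ref{lem:two} iii) gives
$$y_{ij}=-4(\alpha_i+\alpha_j)[1_{e_i+e_j}]-4(\beta_i+\beta_j)[\chi_i\chi_j],$$
and then Lemma \ref{lem:two} ii) gives
$$\sum_{i<j}\|y_{ij}\|^2=16\sum_{i<j}\big(|\alpha_i+\alpha_j|^2+|\beta_i+\beta_j|^2\big)=16(n-2)\sum_i\|w_i\|^2.$$
Now apply Proposition \ref{prop:second} with $b=5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:radial} and \ref{lem:nonradial}, the least eigenvalue of $\pi_2(\Delta)$ is $4\theta_n<4(n-3)$. A representation without invariant vectors is the direct sum of a multiple of $\pi_2$ and a representation to which Theorem \ref{thm:unique} applies. Hence $\mu_n=4\theta_n$, and Lemma \ref{lem:sym} gives the value of $\kappa_n$. Finally, (\ref{eq:lower}) with $\pi=\pi_2$ and $\delta=0$ shows that $\theta_n\ge n-3-o(1)$.
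\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pra}]
A component is an orbit of $\Gamma$ in $\Hom(F_n,G)$, and the transition operator is $1-\Delta/(4n(n-1))$. The functions of mean zero on the orbit contain no nonzero invariant vector, so Theorem \ref{thm:main} gives the bound. A surjection $G\to\bZ/2$ maps the orbit equivariantly onto $\Hom(F_n,\bZ/2)\setminus\{0\}$. In that case $\pi_2$ occurs in the functions on the orbit, and equality holds.
\end{proof}

\section{Future Research}\label{sec:future}

\paragraph{Small Rank.} Our argument needs $n$ to be large at several points, and it says nothing about Serre's original question on $\SL_3(\bZ)$.

\begin{problem}
Find the least $n_0$ such that $\mu_n=4\theta_n$ for all $n\ge n_0$.
\end{problem}

\paragraph{The Next Representation.} The constant $\varepsilon_0$ of Theorem \ref{thm:unique} comes from an iteration that we have not optimized. Its optimal value would give a sharper form of Corollary \ref{cor:pra} for the components in which $\pi_2$ does not occur.

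\begin{problem}
For large $n$, determine the infimum of the spectrum of $\pi(\Delta)$ over the representations $\pi$ that contain neither the trivial representation nor $\pi_2$. Is it attained by an action on the generating tuples of a finite group?
\end{problem}

\end{document}
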